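# Modular character sheaves, finite reductive groups, and the nilpotent cone

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that unipotent character sheaves with coefficients of characteristic $\ell$ model the unipotent $\ell$-blocks of a split finite reductive group $G(q)$ with connected centre, as soon as the $\ell$-part of $q-1$ exceeds the number of positive roots. The two theories have the same simple objects, cuspidal objects and decomposition matrix. This holds in every type and for every $\ell$, including bad primes. It follows that the decomposition numbers of modular Springer theory are decomposition numbers of $G(q)$. We also prove Mautner's cleanness conjecture.

## 1. Introduction

Let $G$ be a complex connected reductive group. Except in Theorem D and §7, we assume that its centre is connected. Fix a Borel subgroup $B=TU$, with Weyl group $W$ and length function $|w|$. Put $N=\dim U$, $r=\dim T$ and $d=\dim G$. Let $G(q)$ be the split finite group with the same root datum. Let $\ell$ be any prime, and let $K$ be a sufficiently large finite extension of $\mathbb Q_\ell$, with integers $O$, uniformizer $\varpi$ and residue field $k$.

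Achar, Henderson, Juteau and Riche constructed the Springer correspondence with arbitrary coefficients [AHJR], and then its generalized version [A1–A3]. The stated goal of that programme is a theory of modular character sheaves that mimics modular representations of $G(q)$ [A5]. They recorded that, for $GL_n$, their combinatorics resembles that of $GL_n(q)$ with $q\equiv1 \pmod \ell$ [A1].

### Previous results

- The decomposition matrix of $W$ embeds in that of the nilpotent cone $\mathcal N$ (Juteau [J]). For $GL_n$, the decomposition matrix of $\mathcal N$ and the unipotent decomposition matrix of $GL_n(q)$, $q\equiv 1\pmod\ell$, are both that of the Schur algebra (Mautner [M], Dipper–James [DJ]). I know of no such comparison in other types. Sandvik [S] developed modular character sheaves on Lie algebras.
- In characteristic zero, Lusztig gave matching classifications of unipotent characters and unipotent character sheaves [L1, L3]. Character sheaves form a centre or trace of the Hecke category [BFO, BN, LNY]. A derived version with modular coefficients is in [E1].
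- Eteve and Zhu identified the trace of Frobenius on the Hecke category with representations of $G(q)$ [E1, E2, Z]. Eteve [E3] then interpolated $q$ by a parameter. He proved genericity of decomposition matrices, and local constancy of unipotent blocks around each prime power.
- Mautner's cleanness conjecture was known when $\ell\nmid|W|$, in type $A$, in exceptional types, and in a few small ranks [A4, AC].

### New results

For $w\in W$ put $\widetilde Y_w=\{(g,xU):x^{-1}gx\in BwB\}$. Let $K_w$ be the $!$-direct image on $G$ of the constant sheaf on $\widetilde Y_w$. For $\Lambda\in\{K,O,k\}$, let $\mathrm{CS}(\Lambda)$ be the Serre subcategory of $\mathrm{Perv}_G(G,\Lambda)$ generated by the ${}^pH^iK_w$ with coefficients in $\Lambda$. The simple objects of $\mathrm{CS}(K)$ are Lusztig's unipotent character sheaves. (He uses $Y_w=\widetilde Y_w/T$, which gives the same Serre subcategory.)

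Let $\mathcal U(\Lambda)$ be the category of finitely generated modules in the unipotent $\ell$-blocks of $\Lambda G(q)$.

Put $R=\mathbb Z[X_*(T)]$, and let $J$ be the augmentation ideal of $R^W$. We will see that $R^W$ acts on the identity functors of both categories. Write $\mathrm{CS}_n$ and $\mathcal U_n$ for the objects killed by $J^n$. Over $k$, these subcategories exhaust the categories, and every simple object occurs already for $n=1$.

In Theorems A–C, we assume $\ell\mid q-1$ and let $\ell^a$ be the $\ell$-part of $q-1$.

**Theorem A.** *If $\ell^a\ge n(N+1)$, there is an equivalence of abelian categories*
$$\mathrm{CS}_n(k)\simeq\mathcal U_n(k).$$
*A sheaf is killed by parabolic restriction to a standard Levi subgroup $L$ if and only if the corresponding module is killed by Harish-Chandra restriction to $L(q)$.*

So for $\ell^a>N$ there is a bijection $\mathcal F\mapsto V_{\mathcal F}$ between simple objects, and it preserves cuspidality. For $\ell^a\geq 2(N+1)$ it also preserves $\mathrm{Ext}^1$.

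**Theorem B.** *If $\ell^a>N$, there is a bijection $\mathcal A\mapsto\rho_{\mathcal A}$ from the simple objects of $\mathrm{CS}(K)$ to the unipotent characters of $G(q)$ such that*
$$[\mathcal A\bmod\ell:\mathcal F]=[\rho_{\mathcal A}\bmod\ell:V_{\mathcal F}]$$
*for every simple $\mathcal F\in\mathrm{CS}(k)$. The multiplicity of $\rho_{\mathcal A}$ in the Deligne–Lusztig character $\mathsf R_w$ is $(-1)^r\chi(\dot wU,\mathcal A)$, where $\chi$ denotes Euler characteristic.*

For $E\in\operatorname{Irr}KW$, let $\mathrm{IC}_E\in\mathrm{Perv}_G(\mathcal N,K)$ be its Springer correspondent.

**Theorem C.** *Suppose $\ell^a>N$. There is a bijection $E\mapsto\rho(E)$ from $\operatorname{Irr}KW$ onto the principal series unipotent characters, and an injection $\iota$ from the composition factors of the Springer sheaf $\mathrm{Spr}(k)$ to the simple $kG(q)$-modules, such that*
$$[\mathrm{IC}_E\bmod\ell:\mathcal S]=[\rho(E)\bmod\ell:\iota(\mathcal S)].$$

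**Theorem D (Mautner's conjecture [A4, Conjecture 1.2]).** *Let $G$ be any complex connected reductive group, and let $\ell$ be a good prime not dividing $|Z(G)/Z(G)^\circ|$. The reduction modulo $\ell$ of every characteristic zero cuspidal local system on a nilpotent orbit is clean: its $!$-, intermediate and $*$-extensions coincide.*

For Theorems A and B we identify the abelian category of integral character sheaves with modules over the fibre at $t=1$ of a truncation of Eteve's family (§§3–4). This fibre is not semisimple in characteristic zero, and the family is not flat there. In §5 we show that its simple modules nevertheless deform. Theorem C follows by localizing at $1\in G$. The proof of Theorem D is independent of the rest.

The two recent results we rely on are stated as Theorems I and II. The bound $\ell^a>N$ is not claimed to be optimal.

## 2. Soergel bimodules and their traces

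Let $I\subset R$ be the augmentation ideal. By the Pittie–Steinberg theorem [St], $R^W$ is a polynomial ring over a Laurent polynomial ring, and $R$ is free over it. The quotient $R/JR$ is the $K$-ring of the dual flag variety, which has dimension $N$. Hence $R/J^nR$ is free of finite rank over $\mathbb Z$, and
$$I^{n(N+1)}\subset J^nR.\tag{1}$$

Let $\mathsf S$ be the category of finite direct sums of Bott–Samelson bimodules $R\otimes_{R^{s_1}}\cdots\otimes_{R^{s_m}}R$. It is $R^W$-linear, monoidal and closed under duals. Let $X_w$ be the object attached to a chosen reduced word for $w$, and put $\mathbf X=\bigoplus_wX_w$.

### 2.1. The Hecke category

Write $D(Y)$ for the stable $\infty$-category of all complexes of sheaves of $O$-modules on $Y$, in the classical topology. Perverse sheaves are always constructible. Give $D(G)$ the convolution $\star=m_!(-\boxtimes-)$.

Let $j_w:BwB\to G$ be the inclusion, and define $\tau_w:BwB\to T$ by $u\dot wtu'\mapsto t$. For $\Phi\in D(T)$ put
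$$\Delta_w(\Phi)=j_{w!}\tau_w^*\Phi\,[|w|+d],\qquad\nabla_w(\Phi)=j_{w*}\tau_w^*\Phi\,[|w|+d].$$
Write $V_T$ for the local system attached to an $R\otimes O$-module $V$. Put $\mathcal L=(R\otimes O)_T$, $\Delta_w=\Delta_w(\mathcal L[r])$ and $\nabla_w=\nabla_w(\mathcal L[r])$.

The object $e=\Delta_1$ is the $!$-direct image of the dualizing complex of the contractible universal cover of $B$. It is therefore an idempotent algebra. The category $\mathcal H=e\star D(G)\star e$ consists of the complexes that are locally constant on Bruhat cells. It is compactly generated by the $\Delta_w$.

**Theorem I** (Taylor [T] over fields; Eberhardt–Eteve [EE] over $\mathbb Z$, hence over $O$). *There is a monoidal equivalence $\mathcal H\simeq\operatorname{Ind}K^b(\mathsf S\otimes O)$ matching monodromy with the bimodule structure. The object attached to $(s_1,\dots,s_m)$ has finite filtrations by the $\Delta_w$ and by the $\nabla_w$, with multiplicities given by $\prod(1+s_i)\in\mathbb ZW$. The $\nabla$-filtration gives a filtration of the bimodule, over $\mathbb Z$, by twisted bimodules $R_w$, with the copies of $R_1$ at the bottom.*

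By induction on length, $\mathbf X$ generates all the $\Delta_w$. So every object of $\mathsf S$ is a retract of a bounded complex of sums of copies of $\mathbf X$, and hence of the degree zero term of that complex.

### 2.2. Interpolating Frobenius

The following is a truncated form of Eteve's interpolation [E3]. Put
$$\mathbf B_n=\mathbb Z\big[t^{\pm1},\tbinom{t-1}{i}:i<n(N+1)\big]\subset\mathbb Q(t).$$

**Lemma 2.1.** *For $X\in\mathsf S$, applying*
$$e^\lambda\longmapsto e^\lambda\sum_{i<n(N+1)}\tbinom{t-1}{i}(e^\lambda-1)^i\tag{2}$$
*in each tensor factor defines an automorphism $\psi_t$ of $(X/J^nX)\otimes\mathbf B_n$. The rule $f\mapsto\psi_tf\psi_t^{-1}$ is a monoidal automorphism of $(\mathsf S/J^n)\otimes\mathbf B_n$.*

*Proof.* After tensoring with $\mathbb Q$ and completing at $J$, the logarithm identifies $X$ with the completion of a graded Bott–Samelson bimodule. Formula (2) is then multiplication by $t^i$ in degree $i$. So $\psi_t$ is well defined, is compatible with tensor products, and has a power of $t$ as its determinant. By (1), its matrix entries lie in $\mathbf B_n$. Conjugation by $\psi_t$ preserves the rationalized morphism spaces, since they are graded.

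It remains to show that $\operatorname{Hom}_{\mathsf S}(X,Y)/J^n$ is a direct summand of $\operatorname{Hom}_{\mathbb Z}(X/J^n,Y/J^n)$. The right $R$-linear maps $X\to Y$ form the bimodule $Y\otimes_RX^\vee\in\mathsf S$. The bimodule maps are its central elements. For $w\ne1$, the bimodule $R_w$ has no nonzero central element. So the bimodule maps form the bottom step of the filtration in Theorem I, which is a direct summand over $R^W$. Now reduce modulo $J^n$, and note that the right $R$-linear maps form a saturated subgroup of the $\mathbb Z$-linear maps. ∎

For a rigid monoidal category $\mathsf C$ with a monoidal automorphism $\psi$, the twisted horizontal trace $\operatorname{Tr}(\mathsf C,\psi)$ has the same objects as $\mathsf C$. Its morphisms from $X$ to $Y$ are
$$\int^{Z,Z'}\operatorname{Hom}(1,Z\otimes Z')\otimes\operatorname{Hom}(\psi(Z')\otimes X\otimes Z,\,Y).\tag{3}$$
Composition is $[u',f']\circ[u,f]=[(1\otimes u'\otimes1)u,\ f'(1\otimes f\otimes1)]$. For our categories, exchanging left and right identifies the traces of $\psi$ and $\psi^{-1}$, so this choice of convention does not matter.

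For a homomorphism $\mathbf B_n\to\Lambda$ with $t\mapsto c$, put
$$E_n(\Lambda,c)=\operatorname{End}(\mathbf X)\quad\text{in}\quad\operatorname{Tr}\big((\mathsf S/J^n)\otimes\Lambda,\psi_c\big).$$
For $\Lambda=k$ and an integer $c$, we use the homomorphism that factors through $O$. The coend can be computed with $Z=Z'=\mathbf X$. So $E_n(\Lambda,c)$ is finite over $\Lambda$, and it commutes with base change. The ring $R^W$ maps to its centre.

**Lemma 2.2.** *Suppose $\ell\mid q-1$ and $\ell^a\ge n(N+1)$. Let $O\langle z\rangle$ be the $\varpi$-adic completion of $O[z]$. Then $t\mapsto1+(q-1)z$ defines a homomorphism $\mathbf B_n\to O\langle z\rangle$, and*
$$E_n\big(O\langle z\rangle,1+(q-1)z\big)/\varpi=E_n(k,1)[z].$$
*Setting $z=1$ gives $E_n(k,q)=E_n(k,1)$.*

*Proof.* For $1\le i<\ell^a$,
$$\binom{(q-1)z}{i}=\frac{(q-1)z}{i}\prod_{j=1}^{i-1}\Big(\frac{(q-1)z}{j}-1\Big)\in\ell\,\mathbb Z_\ell[z].$$
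So (2) is the identity modulo $\ell$. ∎

### 2.3. Finite groups

Here $q$ is any prime power not divisible by $\ell$. Let $\widehat{\mathsf S}$ be the $J$-adic completion of $\mathsf S\otimes O$. It carries the automorphism $\psi_q$ induced by $e^\lambda\mapsto e^{q\lambda}$.

**Theorem II** (Eteve [E1, E2], [E3, §1.1]; see also Zhu [Z]). *The categorical trace of $\psi_q$ on $\operatorname{Ind}K^b(\widehat{\mathsf S})$ is the derived category of the unipotent blocks of $OG(q)$. The trace functor $\mathrm{tr}$ sends the objects of $\widehat{\mathsf S}$ to a generating family of finitely generated projective modules. It sends $\Delta_w$ to the component in these blocks of the Deligne–Lusztig complex $R\Gamma_c(Y(\dot w),O)[|w|]$, with $R$ acting through the finite torus.*

Morphisms in the categorical trace between objects of $\widehat{\mathsf S}$ are computed by the derived version of (3), whose $H^0$ is (3). This is the usual formula for rigid categories; see [GHW], or the argument in §3. Put $M_V(X)=R\operatorname{Hom}(\mathrm{tr}X,V)$.

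**Corollary 2.3.**

1. *The functor $V\mapsto M_V(\mathbf X)$ is an equivalence $\mathcal U_n(O)\simeq\text{mod-}E_n(O,q)$.*
2. *The algebra $E_1(K,q)$ is semisimple. Its simple modules are the $M_\rho(\mathbf X)$ with $\rho$ unipotent, and $\chi(M_\rho(\Delta_w))=(-1)^{|w|}\langle\rho,\mathsf R_w\rangle$.*
3. *The Harish-Chandra restriction of $V$ to $L(q)$ vanishes if and only if $M_V(X_w)=0$ for all $w\in W_L$.*

*Proof.* Part 1 is Morita theory.

For an irreducible $\rho$, the ring $R^W$ acts by scalars. On a nonzero $M_\rho(\Delta_w)$, these scalars come from a character $\theta$ of the finite torus, in the geometric conjugacy class attached to $\rho$ [DL]. So $J$ acts by zero exactly when $\theta=1$. This gives part 2.

The vanishing in part 3 is equivalent to $M_V(\Delta_w)=0$ for all $w\in W_L$. These Deligne–Lusztig complexes are Harish-Chandra induced from those of $L(q)$, and the latter generate. ∎

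## 3. The trace of the identity

Let $\mathrm{Av}_\sharp$ and $\mathrm{Av}_*$ be the left and right adjoints of the forgetful functor $D_G(G)\to D(G)$. Put $\mathrm{ch}=\mathrm{Av}_\sharp[-d]$. For $\mathcal F\in D_G(G)$ put
$$M_{\mathcal F}(X)=R\operatorname{Hom}(\mathrm{ch}X,\mathcal F)=R\operatorname{Hom}_{D(G)}(X,\mathcal F[d]).$$
The maps $(g,h)\mapsto gh$ and $(g,h)\mapsto hg$ to the stack $G/G$ are isomorphic. This and the definitions give
$$\mathrm{ch}(X\star Y)\cong\mathrm{ch}(Y\star X),\qquad\mathrm{ch}\,\Delta_w(O_T)=K_w[\dim\widetilde Y_w].\tag{4}$$

Let $H\subset B$ be the contractible factor of an Iwasawa decomposition of $G$. Then $G/H$ is a compact oriented manifold of real dimension $d$. Objects of $\mathcal H$ are $H$-equivariant, so Poincaré duality gives
$$\mathrm{ch}\cong\mathrm{Av}_*\quad\text{on }\mathcal H.\tag{5}$$

The next result is an integral form of the trace theorem of [BN, LNY].

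**Proposition 3.1.** *For $X,Y\in\mathsf S$, the complex $R\operatorname{Hom}(\mathrm{ch}X,\mathrm{ch}Y)$ lies in degrees $\le0$. Its $H^0$ is the morphism space in $\operatorname{Tr}(\mathsf S\otimes O,\mathrm{id})$, compatibly with composition. The actions of $R^W$ through $X$ and through $Y$ agree on every cohomology group.*

*Proof.* The group $\Gamma=G\times G^{\mathrm{op}}$ acts on $G$ on the left by $(g,h)x=gxh$, and on the right by $x(g,h)=hxg$. Both actions are transitive, and in both the stabilizer of $1$ is $G_\Delta=\{(g,g^{-1})\}$.

By the Künneth formula, the Hecke category of $\Gamma$ is $\mathcal H_\Gamma=\mathcal H\otimes\mathcal H^{\mathrm{rev}}$. It has unit $e_\Gamma=e\boxtimes e$, and is compactly generated by the $Z\boxtimes Z'$ with $Z,Z'\in\mathsf S$. It acts on $\mathcal H$ by
$$(Z\boxtimes Z')\cdot X=Z\star X\star Z',\qquad X\cdot(Z\boxtimes Z')=Z'\star X\star Z.$$

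Consider the $D(\Gamma)$-linear functor
$$\mu:D(\Gamma)\star e_\Gamma\to D(G),\qquad C\mapsto C\cdot e.$$
Up to shift, it is the inclusion into $D(\Gamma/H_\Delta)$ followed by direct image along the proper map $\Gamma/H_\Delta\to\Gamma/G_\Delta$. The first functor has left adjoint $-\star e_\Gamma$, and the second has left adjoint the inverse image. Both left adjoints are $D(\Gamma)$-linear, by associativity and by base change respectively.

The comonad $\mu^L\mu$ is therefore right convolution with a coalgebra $\mathcal K=\mu^L(e)\in\mathcal H_\Gamma$. Adjunction gives
$$R\operatorname{Hom}(\mathcal K,C)=R\operatorname{Hom}(e,C\cdot e)\qquad(C\in\mathcal H_\Gamma).$$
So $\mathcal K$ is compact. Its comultiplication corresponds to the composition $e\to C\cdot e\to C\cdot C'\cdot e$.

Now pass to equivariant objects for the left action of $G_\Delta$. The source of $\mu$ becomes $D(G_\Delta\backslash\Gamma)\cdot e_\Gamma=\mathcal H$, and the target becomes $D_G(G)$. By (5), $\mu$ becomes a shift of $\mathrm{ch}$. Therefore
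$$R\operatorname{Hom}(\mathrm{ch}X,\mathrm{ch}Y)=R\operatorname{Hom}(X\cdot\mathcal K,Y),$$
with composition given by the coalgebra structure.

For any compact $\mathcal K$, the right side is the derived coend of
$$R\operatorname{Hom}(\mathcal K,Z\boxtimes Z')\otimes R\operatorname{Hom}(Z'\star X\star Z,Y)$$
over $Z,Z'\in\mathsf S\otimes O$. Indeed, both expressions are exact in $\mathcal K$, and they agree on the generators by Yoneda's lemma.

For our $\mathcal K$, both factors lie in degree zero by Theorem I. So the coend lies in degrees $\le0$, and its $H^0$ is (3) with the stated composition. The two actions of $R^W$ already agree on the second factor. ∎

## 4. The abelian category of character sheaves

We show that $\mathcal F\mapsto M_{\mathcal F}(\mathbf X)$ is exact and faithful on character sheaves. Closely related exactness theorems appear in [BFO, BY, GIT]. We give a direct proof over $O$.

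### 4.1. Parabolic restriction

For a parabolic subgroup $P=LU_P$, with maps $G\xleftarrow{i}P\xrightarrow{p}L$, put $\mathrm{Res}=p_*i^!$. By Braden's theorem [Br], on equivariant constructible complexes this agrees with the functor $p_!i^*$ for the opposite parabolic.

**Lemma 4.1.** *$\mathrm{Res}$ is t-exact.*

*Proof.* First take coefficients in $k$. Let $\mathcal F$ be an equivariant perverse sheaf. Choose an adapted $G$-stable stratification in which each stratum $Z$ consists of conjugacy classes of one dimension $c$. Then $\dim Z=c+b$, where $b$ is the dimension of the image of $Z$ in $T/W$.

If the $L$-class of $l\in L$ has dimension $c'$, then $\dim(Z\cap lU_P)\le(c-c')/2$ by [L2, Proposition 1.2]. So $Z$ contributes to $(p_!i^*\mathcal F)_l$ only in degrees $\le-b-c'$. The set of such $l$ with $Z\cap lU_P\ne\emptyset$ has dimension at most $b+c'$. Hence $p_!i^*$ is right t-exact. Duality and Braden's theorem give exactness.

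Over $O$, torsion perverse sheaves are extensions of perverse $k$-sheaves. For torsion-free ones, reduce modulo $\varpi$ and apply Nakayama's lemma. ∎

Let $\mathcal M\subset\mathrm{Perv}_G(G,O)$ consist of the $\mathcal F$ such that, for every $P$, the complex $\mathrm{Res}\,\mathcal F$ is locally constant with unipotent monodromy along the orbits of the torus $Z(L)$. By Lemma 4.1, $\mathcal M$ is a Serre subcategory.

**Lemma 4.2.** *$\mathrm{CS}(O)\subset\mathcal M$.*

*Proof.* Let $\mathcal B$ be the flag variety. The complex $K_w$ is an iterated extension of shifts of the direct image $K'_w$ of the constant sheaf on $Y_w=\{(g,b):\mathrm{pos}(b,gb)=w\}$.

Let $\mathcal G$ be the $!$-direct image of the constant sheaf under the map $U_P\times\mathcal B\to\mathcal B^2$, $(u,b)\mapsto(b,ub)$. Then $p_!i^*K'_w$ is obtained by pulling $\mathcal G$ back to $\{(l,b,b'):\mathrm{pos}(b,lb')=w\}$ and pushing forward to $L$.

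The complex $\mathcal G$ is equivariant under $P\times_LP$. This group has finitely many orbits on $\mathcal B^2$, with connected stabilizers. Each orbit is stable under $1\times Z(L)$, because $Z(L)$ acts trivially on the flag variety of $L$. So $\mathcal G$ is built from constant sheaves on orbits, extended by zero, and each of these contributes a $Z(L)$-equivariant complex on $L$. ∎

### 4.2. Reduction to good elements

Call $v\in W$ *good* if it is elliptic in a standard parabolic subgroup $W_L$, and some power of its lift to the braid monoid is left divisible by the lift of the longest element of $W_L$. Every element of $W$ can be carried to a good one by conjugations by simple reflections that do not increase length [GP, Theorems 3.2.7, 3.2.9, 4.3.3].

The next lemma adapts the reduction method of [DL].

**Lemma 4.3.** *Let $\mathcal C\subset D(T)$ be stable under $W$, under translations, and under convolution with $\alpha^\vee_!O[1]$ for every coroot $\alpha^\vee:\mathbb C^\times\to T$. For $\Phi\in\mathcal C$, the object $\mathrm{ch}\,\Delta_w(\Phi)$ is an iterated extension of objects $\mathrm{ch}\,\Delta_v(\Phi')$ with $v$ good and $\Phi'\in\mathcal C$.*

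*Proof.* Put $u_w=O_{U\dot wU}[2N+|w|]$, so that $\Delta_w(\Phi)=u_w\star\Phi[r]$. Up to translations, $u_w\star u_{w'}=u_{ww'}$ when lengths add, and $\Phi\star u_s=u_s\star s\Phi$.

Let $\alpha$ be the root of $s$. The line $\dot sU_\alpha\dot s$ consists of the point $\dot s^2$ and a copy of $\mathbb C^\times$ in $BsB$. This decomposition gives a triangle
$$u_s\star\alpha^\vee_!O[1]\to u_s\star u_s\to u_1\star\delta_{\dot s^2}\to.$$

Suppose $|sws|=|w|$ and $sws\ne w$. Then $\{w,sws\}=\{sw',w's\}$ with $w'$ shorter, and (4) lets us replace $w$ by $sws$.

Suppose instead that $w=sw's$ with $|w'|=|w|-2$. Then (4) and the triangle reduce us to $w'$ and $w's$. Conclude by induction on length. ∎

The following argument is modelled on [BR].

**Lemma 4.4.** *Let $v$ be good, with $L=G$. Then $\widetilde Y_v$ is affine, $G$ acts freely on it, and $\widetilde Y_v\to G$ is smooth.*

*Proof.* The map $(g,b)\mapsto(g,b,gb,\dots,g^mb)$ embeds $Y_v$ as a closed subvariety of $G\times\mathcal O(v,\dots,v)$. Here the second factor is the variety of chains of flags with the given relative positions. It depends only on the product of those positions in the braid monoid [De]. For suitable $m$, it is therefore an iterated $\mathbb A^1$-bundle over $\mathcal O(w_0)=G/T$.

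So $Y_v$ is affine, and its stabilizers lie in tori. The $T$-torsor $\widetilde Y_v$ is also affine. Its stabilizers are in addition unipotent, hence trivial.

For $g\in BvB$, a covector annihilating the image of the differential at $(g,U)$ is an element $\xi\in\mathfrak u\cap\mathrm{Ad}_g\mathfrak u$ fixed by $\mathrm{Ad}_g$. Then $\exp\xi$ stabilizes $(g,U)$, so $\xi=0$. ∎

### 4.3. Exactness

**Proposition 4.5.** *For $\mathcal F\in\mathcal M$ and $X\in\mathsf S$, the complex $M_{\mathcal F}(X)$ is a finitely generated $O$-module in degree zero. If $M_{\mathcal F}(\mathbf X)=0$, then $\mathcal F=0$.*

*Proof.* Define the constructible complex $h_w=\tau_{w*}j_w^!\mathcal F[-|w|]$ on $T$. Then
$$M_{\mathcal F}(\Delta_w(\Phi))=R\operatorname{Hom}(\Phi,h_w).\tag{6}$$
For $w\in W_L$, base change shows that $h_w$ is unchanged when $(G,\mathcal F)$ is replaced by $(L,\mathrm{Res}\,\mathcal F)$.

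*Step 1: $h_w$ is locally constant, and $M_{\mathcal F}(\Delta_w)$ lies in degrees $\le0$.*

First let $w=v$ be good. By Lemma 4.1 we may assume $L=G$. Equivariance under conjugation by $T$ makes $h_v$ locally constant along the subtorus $(v^{-1}-1)T$. It is also locally constant along $Z(G)$. These subtori generate $T$ because $v$ is elliptic, so $h_v$ is locally constant.

By Lemma 4.4, the quotient $BvB/_{\mathrm{ad}}U=\widetilde Y_v/G$ is a smooth affine variety. By the smoothness in that lemma, $j_v^!\mathcal F[-|v|]$ is the unshifted inverse image of a perverse sheaf on this quotient. Artin vanishing gives $h_v\in{}^pD^{\le0}$. So $M_{\mathcal F}(\Delta_v)=(h_v)_1[-r]$ lies in degrees $\le0$.

Now let $w$ be arbitrary. A complex on $T$ is locally constant if and only if it is right orthogonal to the class $\{\Phi:\mathcal L\star\Phi=0\}$. Apply (6) and Lemma 4.3 to this class, and then to the extension closure of the $\mathcal L[r-i]$ with $i\ge0$. This proves Step 1.

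In particular $M_{\mathcal F}(\Delta_w)=(h_w)_1[-r]$ is a perfect complex of $O$-modules. The same then holds with $\Delta_w$ replaced by any compact object of $\mathcal H$.

*Step 2: if $\mathcal F$ has coefficients in $k$, then $M_{\mathcal F}(\nabla_w)$ lies in degrees $\ge0$.*

Work over $k$. Let $V$ be a finite-dimensional $R\otimes k$-module. Verdier duality and (5) give
$$R\operatorname{Hom}_{R\otimes k}\big(V,M_{\mathcal F}(\nabla_w)\big)=R\operatorname{Hom}\big(\nabla_w(V_T[r]),\mathcal F[d]\big)=R\operatorname{Hom}\big(\mathbb D\mathcal F,\mathrm{ch}\,\Delta_w(V_T^*)\big).$$
Take $V$ to be the lowest cohomology module of $M_{\mathcal F}(\nabla_w)$. We see that it suffices to prove $\mathrm{ch}\,\Delta_w(\Phi)\in{}^pD^{\ge0}$ for every locally constant constructible complex $\Phi$ in degrees $\ge0$.

By Lemma 4.3 we may take $w=v$ good. For an equivariant perverse sheaf $\mathcal F'$ we have
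$$R\operatorname{Hom}(\mathcal F',\Delta_v(\Phi))=R\operatorname{Hom}(p_!i^*\mathcal F',\Delta_v^L(\Phi)).$$
By (5) and Lemma 4.1, we may therefore assume $L=G$. Then $\mathrm{ch}\,\Delta_v(\Phi)$ is the $!$-direct image of $\tau_v^*\Phi[\dim\widetilde Y_v]$ from the smooth affine variety $\widetilde Y_v$. It lies in ${}^pD^{\ge0}$ by Artin vanishing.

*Step 3: concentration in degree zero.*

For $k$-sheaves, apply Steps 1 and 2 to the two filtrations of $X$. The result for torsion objects follows by extensions. For torsion-free $\mathcal F$, apply it to $\mathcal F/\varpi$ and use Nakayama's lemma.

*Step 4: faithfulness.*

Suppose $M_{\mathcal F}(\mathbf X)=0$. We may replace $\mathcal F$ by $\mathcal F/\varpi$. All the $h_w$ vanish. Put $\mathcal F'=\mathbb D\mathcal F$. Then the $U\times U$-equivariant complex with stalks $R\Gamma_c(xU,\mathcal F')$ vanishes. As in [MV], it follows that $\mathrm{Spr}\star\mathcal F'=0$, where $\mathrm{Spr}$ is the Springer sheaf on the unipotent variety.

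The fundamental class of $\mathcal B$ gives an injection $\delta_1\to\mathrm{Spr}$. Let $\mathcal Q$ be its cokernel. Then $\mathcal F'[1]\cong\mathcal Q\star\mathcal F'$. The right side lies in ${}^pD^{\ge0}$ because multiplication is an affine morphism. So $\mathcal F'=0$. ∎

Consequently, for $\mathcal F\in\mathcal M$,
$$\mathrm{Res}\,\mathcal F=0\iff h_w=0\ \text{ for all }w\in W_L\iff M_{\mathcal F}(X_w)=0\ \text{ for all }w\in W_L.\tag{7}$$

Define $\mathrm{CS}_n(O)=\{\mathcal F\in\mathcal M:J^nM_{\mathcal F}(\mathbf X)=0\}$.

**Theorem 4.6.** *We have $\mathrm{CS}(O)=\bigcup_n\mathrm{CS}_n(O)$, and $\mathcal F\mapsto M_{\mathcal F}(\mathbf X)$ is an equivalence*
$$\mathrm{CS}_n(O)\simeq\text{mod-}E_n(O,1).$$

*Proof.* Put $Q=\mathrm{ch}(\mathbf X\otimes_R^LR/J^nR)$. By (1), (4) and the $\Delta$-filtration of $\mathbf X$, this is an iterated extension of shifts of the $K_w$. So its perverse cohomology lies in $\mathrm{CS}(O)$.

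By Proposition 3.1, the complex
$$M_Q(\mathbf X)=R\operatorname{Hom}(\mathrm{ch}\mathbf X,\mathrm{ch}\mathbf X)\otimes_R^LR/J^nR$$
lies in degrees $\le0$ and has $H^0=E_n(O,1)$. By Proposition 4.5, $Q\in{}^pD^{\le0}$, and $Q^0={}^pH^0Q$ lies in $\mathrm{CS}_n(O)$ with $M_{Q^0}(\mathbf X)=E_n(O,1)$.

For $\mathcal F\in\mathrm{CS}_n(O)$, composition with $\mathrm{ch}\mathbf X\to Q^0$ gives
$$\operatorname{Hom}(Q^0,\mathcal F)=\operatorname{Hom}_R\big(R/J^nR,M_{\mathcal F}(\mathbf X)\big)=M_{\mathcal F}(\mathbf X).$$
So $Q^0$ is a projective generator with endomorphism ring $E_n(O,1)$. This proves the equivalence, and also that $\mathrm{CS}_n(O)\subset\mathrm{CS}(O)$.

Conversely, $K_w$ lies in the thick subcategory generated by $Q'=\mathrm{ch}(\mathbf X\otimes_R^LR/I)$. By the last assertion of Proposition 3.1 and the Tor spectral sequence, a power of $J$ kills the cohomology of $M_{Q'}(\mathbf X)$. So every ${}^pH^iK_w$ lies in some $\mathrm{CS}_n(O)$. ∎

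The equivalence makes $R^W$ act on the identity functor of $\mathrm{CS}(O)$. Inverting $\varpi$, or passing to objects killed by $\varpi$, gives the corresponding equivalences over $K$ and $k$. They are compatible with modular reduction.

## 5. Proofs of Theorems A and B

**Proof of Theorem A.** Theorem 4.6, Lemma 2.2 and Corollary 2.3(1) give
$$\mathrm{CS}_n(k)\simeq\text{mod-}E_n(k,1)=\text{mod-}E_n(k,q)\simeq\mathcal U_n(k).$$
The assertion about restriction follows from (7) and Corollary 2.3(3). ∎

For Theorem B we must compare simple modules in characteristic zero. Put $\mathbf E=E_1(\mathbb Z[1/N!][t^{\pm1}],t)$, and let $\mathbf E'$ be its quotient by torsion over the base ring. Since $\mathbb Q[t^{\pm1}]$ is a principal ideal domain, $\mathbf E'$ becomes free, of rank $D$ say, after inverting some integer $m$. Write $\mathbf E'(\Lambda,c)$ for its specializations.

**Lemma 5.1.** *If $c=1$ or $c$ is a prime power, then $\mathbf E'(\mathbb Q,c)$ is the maximal semisimple quotient of $E_1(\mathbb Q,c)$.*

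*Proof.* For a prime power $c$, Corollary 2.3(2) shows that $E_1(\mathbb Q,c)$ is semisimple of dimension $\sum_\rho(\dim M_\rho(\mathbf X))^2$. This number is determined by the multiplicities $\langle\rho,\mathsf R_w\rangle$, so it is independent of $c$ [L1, Theorem 4.23]. It must therefore equal the generic rank $D$. This proves the lemma for prime powers.

For $c=1$, we use an auxiliary large prime $p\nmid m$ and a prime power $q'\equiv1\pmod p$. For $p$ sufficiently large, depending only on $G$, the following hold.

- The maximal semisimple quotients of $E_1(\mathbb Q,1)$ and $E_1(\mathbb F_p,1)$ have the same dimension. This is true at almost all primes for any finite algebra over $\mathbb Z[1/N!]$.
- The unipotent characters of $G(q')$ reduce modulo $p$ to distinct irreducible Brauer characters, and these are all the irreducible Brauer characters in the unipotent blocks [P, GH].

We have $E_1(\mathbb F_p,1)=E_1(\mathbb F_p,q')$. By the second fact, its maximal semisimple quotient has dimension $D$. After extending scalars, its simple modules are reductions of lattices in the $M_\rho(\mathbf X)$. By the case $c=q'$, the action on these lattices factors through $\mathbf E'$.

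So the $D$-dimensional algebra $\mathbf E'(\mathbb F_p,1)$ surjects onto a semisimple algebra of dimension $D$, and is itself semisimple. Then $\mathbf E'(\mathbb Q,1)$ is semisimple too, since a nonzero nilpotent ideal would reduce to a nonzero nilpotent ideal. By the first fact, it is the maximal semisimple quotient of $E_1(\mathbb Q,1)$. ∎

**Proof of Theorem B.** Use the family $t=1+(q-1)z$ of Lemma 2.2, with $n=1$. For each simple $\mathcal F\in\mathrm{CS}(k)$, choose a corresponding primitive idempotent of $E_1(k,1)$. By $\varpi$-adic completeness, it lifts to an idempotent
$$\varepsilon_{\mathcal F}\in E_1\big(O\langle z\rangle,1+(q-1)z\big).$$
Its rank on $M_{\mathcal A}(\mathbf X)$, at $z=0$, is $[\mathcal A\bmod\ell:\mathcal F]$. Its rank on $M_\rho(\mathbf X)$, at $z=1$, is $[\rho\bmod\ell:V_{\mathcal F}]$.

Let $\Lambda$ be the semilocalization of the domain $O\langle z\rangle[1/\varpi]$ at $z=0$ and $z=1$. By Lemma 5.1, $\mathbf E'\otimes\Lambda$ is a free separable $\Lambda$-algebra. Over a connected finite étale extension $\Lambda'$, it becomes a product of matrix algebras.

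Choose geometric points of $\operatorname{Spec}\Lambda'$ above $z=0$ and $z=1$. By Lemma 5.1, the standard modules of the matrix factors specialize bijectively to the $M_{\mathcal A}(\mathbf X)$ at the first point, and to the $M_\rho(\mathbf X)$ at the second. This defines the bijection $\mathcal A\mapsto\rho_{\mathcal A}$. The rank of an idempotent is constant on the connected scheme $\operatorname{Spec}\Lambda'$, so the decomposition numbers agree.

Applying the same argument to the projections onto the $X_w$ gives $\dim M_{\mathcal A}(X_w)=\dim M_{\rho_{\mathcal A}}(X_w)$. So the Euler characteristics on the $\Delta_w$ also agree. By Step 1 of Proposition 4.5,
$$\chi(M_{\mathcal A}(\Delta_w))=(-1)^{r+|w|}\chi(U\dot wU,\mathcal A)=(-1)^{r+|w|}\chi(\dot wU,\mathcal A).$$
Comparison with Corollary 2.3(2) gives the multiplicity formula. ∎

## 6. The nilpotent cone: proof of Theorem C

Let $\Omega\subset\mathfrak g$ consist of the elements whose semisimple part is conjugate into a small $W$-stable ball about $0\in\mathfrak t$. This set is $G$-stable and star-shaped, and $\exp:\Omega\to G$ is an open embedding.

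**Lemma 6.1.** *Take $\Omega$ small enough. If $\mathcal F\in\mathrm{CS}(k)$ is simple, then $\exp^*\mathcal F$ is simple or zero. When it is nonzero, it determines $\mathcal F$.*

*Proof.* Recall Lusztig's finite stratification of $G$ [L2, §3]. Let $\Sigma\subset L$ be the preimage of an isolated class of $L/Z(L)$, and put $\Sigma_{\mathrm{reg}}=\{x\in\Sigma:Z_G(x_s)^\circ\subset L\}$. The associated stratum is $Y=G\cdot\Sigma_{\mathrm{reg}}$. The map $G\times^L\Sigma_{\mathrm{reg}}\to Y$ is a Galois covering with group $N_G(L,\Sigma)/L$.

For $x\in\Sigma_{\mathrm{reg}}$, the group $U_P$ acts simply transitively on $xU_P$ by conjugation. So $\mathcal F$ and $p_!i^*\mathcal F$ agree on $\Sigma_{\mathrm{reg}}$ up to shift. By Lemma 4.2, $\mathcal F$ is locally constant on all strata. Hence $\mathcal F=\mathrm{IC}(Y,\mathcal V)$ for one of them.

Moreover, $\mathcal V|_{\Sigma_{\mathrm{reg}}}$ extends to a local system on $\Sigma$ with unipotent monodromy along $Z(L)$. This local system is semisimple by Clifford's theorem. The monodromy along $Z(L)$ is central and unipotent, so it is trivial.

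If $1\notin\overline Y$, then $\exp^*\mathcal F=0$ for small $\Omega$. Otherwise $\Sigma$ is the product of $Z(L)$ and the $L$-class of a unipotent element $u$. Let $N_u$ be the stabilizer of $u$ in $N_G(L)$. Then $Y/G=Z(L)_{\mathrm{reg}}/N_u$ as stacks. We have just shown that $\mathcal V$ is constant on $Z(L)_{\mathrm{reg}}$, so it is given by an irreducible representation of $\pi_0(N_u)$.

The set $Z(L)_{\mathrm{reg}}\cap\exp\Omega$ is a ball minus complex hyperplanes, hence connected. So the restriction of $\mathcal V$ to $Y\cap\exp\Omega$ is irreducible and determines that representation. Finally, $Y\cap\exp\Omega$ determines $Y$. ∎

**Proof of Theorem C.** For $E\in\operatorname{Irr}KW$, let $\mathcal L_E$ denote the associated local system on the regular semisimple locus of $G$ or of $\mathfrak g$. Put $\mathcal A_E=\mathrm{IC}(G,\mathcal L_E)$.

The $\mathcal A_E$ are the simple summands of the Grothendieck–Springer sheaf. By adjunction, they are exactly the simple objects of $\mathrm{CS}(K)$ with nonzero restriction to $T$. This condition is detected by $M(X_1)$, whose dimension is preserved by the bijection of Theorem B. So $\rho(E):=\rho_{\mathcal A_E}$ runs through the principal series unipotent characters.

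By [AHJR, Proposition 5.4], $\mathrm{IC}_E=\mathbb T\,\mathrm{IC}(\mathfrak g,\mathcal L_E)$, where $\mathbb T$ is the Fourier–Sato transform. This transform is a t-exact equivalence on conic complexes, and it commutes with modular reduction.

Since $\Omega$ is star-shaped, restriction to $\Omega$ sends distinct simple conic perverse sheaves to distinct simple ones. Also
$$\mathrm{IC}(\mathfrak g,\mathcal L_E)|_\Omega=\exp^*\mathcal A_E,$$
and the same holds over $O$ for a lattice in $E$.

Compare the composition factors of the reductions of the two sides, using Lemma 6.1. For every composition factor $\mathcal S$ of $\mathrm{Spr}(k)$, there is a unique simple $\mathcal F\in\mathrm{CS}(k)$ with $\exp^*\mathcal F\cong(\mathbb T^{-1}\mathcal S)|_\Omega$. It satisfies
$$[\mathrm{IC}_E\bmod\ell:\mathcal S]=[\mathcal A_E\bmod\ell:\mathcal F]\quad\text{for all }E.$$
Put $\iota(\mathcal S)=V_{\mathcal F}$ and apply Theorem B. ∎

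## 7. Cleanness: proof of Theorem D

The conjecture reduces to simple simply connected groups, and it is known in type $A$ and in exceptional types [A4]. So let $G$ be simply connected of type $B$, $C$ or $D$, and let $\ell$ be odd. We use the following results from [A1, A2].

**(a)** Parabolic induction is exact on equivariant perverse sheaves on nilpotent cones. It is transitive and commutes with $\mathbb T$. Its left and right adjoints, for proper parabolics, kill cuspidal objects.

**(b)** Every simple object of $\mathrm{Perv}_G(\mathcal N,k)$ is a quotient of $\mathrm{Ind}_L^G\mathcal C$ for some Levi subgroup $L$ and some simple cuspidal $\mathcal C$. Moreover
$$\mathbb T\,\mathrm{Ind}_L^G\mathcal C=\mathrm{IC}(Y,f_*\mathcal E).$$
Here $f:\widetilde Y=G\times^L(\mathcal O_L+\mathfrak z(L)_{\mathrm{reg}})\to Y\subset\mathfrak g$ is a Galois covering with group $N_G(L)/L$, and $\mathcal O_L$ is a nilpotent orbit of $L$. The local system $\mathcal E$ is irreducible, and its isomorphism class is invariant under the Galois group.

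**(c)** Reductions of characteristic zero cuspidal pairs are cuspidal. For our $G$ and $\ell$, there is at most one cuspidal pair with each central character.

**Proposition 7.1.** *Every noncuspidal simple $\mathcal S\in\mathrm{Perv}_G(\mathcal N,k)$ is a direct summand of a perverse sheaf induced from a proper Levi subgroup.*

*Proof.* Choose $L\ne G$ and $\mathcal C$ as in (b). Then $\mathbb T\mathcal S=\mathrm{IC}(Y,\mathcal V)$, with $f^*\mathcal V\cong\mathcal E^{\oplus n}$ for some $n$.

Up to isogeny, $L=\prod_iGL_{n_i}\times G_0$ with $G_0$ classical. The group $N_G(L)/L$ acts faithfully by signed permutations of the general linear factors. Let $M\supset L$ be the proper Levi subgroup of type $GL_{\sum n_i}\times G_0$. Then $N_M(L)/L$ contains all the unsigned permutations of factors of equal size. So its index in $N_G(L)/L$ is a power of $2$.

Factor $f$ as
$$\widetilde Y\xrightarrow{f''}Y'=G\times^MY_M\xrightarrow{f'}Y,\qquad Y_M=M\cdot(\mathcal O_L+\mathfrak z(L)_{\mathrm{reg}}).$$
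The degree of $f'$ is this index, which is invertible in $k$. Hence $\mathcal V$ is a direct summand of $f'_*f'^*\mathcal V$.

View $f'^*\mathcal V$ as an $M$-equivariant local system on $Y_M$, and let $\mathcal G$ be its intermediate extension to $\mathfrak m$. The unit and trace for $f''$ make $f'^*\mathcal V$ both a subobject and a quotient of $f''_*\mathcal E^{\oplus n}$. Intermediate extension preserves injections and surjections. So, by (b) for $M$, the sheaf $\mathcal G$ is both a subobject and a quotient of $(\mathbb T\,\mathrm{Ind}_L^M\mathcal C)^{\oplus n}$. In particular, $\mathcal G=\mathbb T\mathcal S'$ for a perverse sheaf $\mathcal S'$ on $\mathcal N_M$.

By (a), $\mathrm{Ind}_M^G\mathcal G$ is both a subobject and a quotient of $\mathrm{IC}(Y,f_*\mathcal E)^{\oplus n}$. It therefore has no nonzero subobject or quotient supported on $\overline Y\setminus Y$. So it is the intermediate extension of its restriction to $Y$.

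To compute that restriction, let $P$ be a parabolic with Levi factor $M$. Suppose $x\in Y\cap\mathfrak p$ projects to $\bar x\in\overline{Y_M}$. The semisimple part of $\bar x$ is $M$-conjugate into $\mathfrak z(L)$, and its centralizer in $G$ has dimension $\dim L$. So it is $M$-conjugate into $\mathfrak z(L)_{\mathrm{reg}}$. Then $x$ is $U_P$-conjugate to $\bar x$, and comparing orbit dimensions gives $\bar x\in Y_M$. Thus the preimage of $Y$ in $G\times^P(\overline{Y_M}+\mathfrak u_P)$ is $Y'$, and
$$\mathbb T\,\mathrm{Ind}_M^G\mathcal S'=\mathrm{IC}(Y,f'_*f'^*\mathcal V).$$
This has $\mathbb T\mathcal S$ as a direct summand. ∎

**Proof of Theorem D.** Let $\mathcal C$ be a simple cuspidal object, attached to an orbit $\mathcal O$. Let $\mathcal S\not\cong\mathcal C$ be simple. We claim that
$$\operatorname{Hom}^\bullet(\mathcal C,\mathcal S)=0=\operatorname{Hom}^\bullet(\mathcal S,\mathcal C)\quad\text{in }D^b_G(\mathcal N,k).$$
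If $\mathcal S$ is not cuspidal, this follows from Proposition 7.1 and (a). If it is cuspidal, it follows from (c), since the central characters differ.

Let $i$ be the inclusion of $\overline{\mathcal O}\setminus\mathcal O$. Every constructible equivariant complex supported there is built from simple objects other than $\mathcal C$. Hence
$$\operatorname{End}(i^*\mathcal C)=\operatorname{Hom}(\mathcal C,i_*i^*\mathcal C)=0,$$
so $i^*\mathcal C=0$. In the same way $i^!\mathcal C=0$. Thus $\mathcal C$ is clean. By (c), this covers all the local systems in the theorem. ∎
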